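\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{{\mathbf 1}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\title[Wulff construction for the $\phi^4_2$ and $\phi^4_3$ measures]
{Sharp interface limit and Wulff construction \\ for the $\phi^4_2$ and $\phi^4_3$ measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

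\begin{abstract}
We study the renormalized $\phi^4_d$ measure, $d=2,3$, on a torus of side $\ell$ at inverse temperature $\beta$. For every large fixed $\beta$ we prove that, as $\ell\to\infty$, the partition of the torus into the two phases satisfies a large deviation principle with speed $\ell^{d-1}$. The rate function is the Euclidean perimeter multiplied by a surface tension $\tau_\beta\in(0,\infty)$. In particular, a small macroscopic droplet of one phase inside the other is a round ball. We also show that $\tau_\beta/\beta$ converges to the van der Waals surface tension. Finally, when $\beta$ and $\ell$ diverge together, at arbitrary relative rates, the large deviations of the order parameter are governed by the Modica-Mortola limit functional.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:1}

In the van der Waals theory, an order parameter profile $\phi$ has free energy
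\begin{equation}
\label{F}
F(\phi)=\int\!\rmd x\,\Big[\frac12|\nabla\phi|^2+W(\phi)\Big],
\end{equation}
where $W$ is a double well with minima at $\pm1$. By the theorem of Modica and Mortola \cite{MM}, on large scales $F$ reduces to a constant $C_W$ times the area of the interface between the phases. Thermal fluctuations are described by the probability with formal density $\exp\{-\beta F\}$, which for quartic $W$ is the $\phi^4_d$ measure. The basic question is whether the reduction to an area functional survives these fluctuations.

For $d=1$ the answer is due to Otto, Weber, and Westdickenberg \cite{OWW} and to Bertini, Butt\`a, and Di Ges\`u \cite{BBD}, whose large deviation principle is our starting point. In that dimension there is no phase transition. The parameter $\beta$ must diverge with the size $\ell$ of the system, and interfaces proliferate once $\ell$ exceeds $\rme^{\beta C_W}$.

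For $d=2,3$ two phases do coexist at low temperature \cite{GJS,FSS}. One therefore expects an area functional already at fixed $\beta$, with a surface tension that accounts for all the fluctuations. A statement of this kind is known as the Wulff construction. It has been proved for the Ising model \cite{DKS,CP,Bod}, see \cite{BIV} for a review and \cite{BBP} for Kac potentials in the van der Waals limit. Much less is known for the continuum $\phi^4_d$ measures. For $d=2$, Bellissard, Fr\"ohlich, and Gidas \cite{BFG} bounded a surface tension from below by a multiple of $\beta$. For $d=3$, Chandra, Gunaratnam, and Weber \cite{CGW} proved that an atypically small magnetization has probability at most $\rme^{-c\ell^2}$, with an unspecified constant and no matching lower bound. On the lattice, surface order bounds hold in the whole coexistence region \cite{GPPS}. Large deviation principles for the continuum measures on a torus are known for fixed $\ell$ and $\beta\to\infty$ \cite{Bar,GST,KM}. An obstacle to going further is that the proofs of the Wulff construction modify individual spins or bonds, at a cost that diverges in the continuum limit.

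Here we prove the Wulff construction for the $\phi^4_2$ and $\phi^4_3$ measures at every sufficiently low temperature. The surface tension does not depend on the direction, so that the equilibrium shape is a ball. We then recover the van der Waals theory as $\beta\to\infty$. In contrast to the one-dimensional case, this requires no relation between $\beta$ and $\ell$.

\section{Notation and results}
\label{sec:2}

Let $d\in\{2,3\}$, $\ell\in\bb N$, $\bb T_\ell=(\bb R/\ell\bb Z)^d$, and $\bb T=\bb T_1$. The inner product and norm of $L^2$ are $(\cdot,\cdot)$ and $\|\cdot\|$. We take
\[
W(\phi)=\frac12(\phi^2-1)^2,\qquad C_W=\int_{-1}^1\!\rmd s\,\sqrt{2W(s)}=\frac43 .
\]
For $\eps=2^{-n}$, $n\ge1$, functions on the lattice $\eps\bb Z^d/\ell\bb Z^d$ are identified with functions constant on cubes of side $\eps$, and $\nabla,\Delta$ then denote finite differences. With $\lambda=2/\beta$ and $C^\eps_M$ the Green function of $M^2-\Delta$ on $\eps\bb Z^d$, set
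\[
a_\eps(M)=-3\lambda C^\eps_M(0)+6\lambda^2\!\int (C^\eps_M)^3,\qquad
\rmd\mu^\eps_{\beta,\ell}\propto\rme^{-\beta F(\phi)-\frac\beta2a_\eps(1)\|\phi\|^2}\prod_x\rmd\phi_x .
\]
The $\phi^4_d$ measure $\mu_{\beta,\ell}$ is the weak limit of $\mu^\eps_{\beta,\ell}$ as $\eps\to0$ in the space of distributions on $\bb T_\ell$ \cite{GRS,Park,HM}.

For a field $f$, we write $f_K(x)$ for its average over the cube of side $K$ centered at $x$. We observe $\phi$ on a scale $K$ such that
\begin{equation}
\label{K}
K\to\infty,\qquad K/\ell\to0 .
\end{equation}
The \emph{phase profile} is $\sigma(s)=\sign\phi_K(\ell s)$, $s\in\bb T$. Finally, define $J\colon L^1(\bb T)\to[0,\infty]$ by
\[
J(f)=\begin{cases}\Per(\{f=1\})&\text{if } f\in BV(\bb T;\{-1,1\}),\\ +\infty&\text{otherwise.}\end{cases}
\]
This functional has compact level sets.

\subsection*{Large deviations at fixed temperature}

The following is our main result.

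\begin{theorem}
\label{t:1}
There exists $\beta_0$ such that for each $\beta\ge\beta_0$ there is $\tau_\beta\in(0,\infty)$ with the following property. If $K=K_\ell$ satisfies \eqref{K}, then for each closed $\mc C$ and open $\mc O$ in $L^1(\bb T)$,
\begin{align*}
\varlimsup_{\ell\to\infty}\frac1{\ell^{d-1}}\log\mu_{\beta,\ell}(\sigma\in\mc C)&\le-\tau_\beta\inf_{\mc C}J,\\
\varliminf_{\ell\to\infty}\frac1{\ell^{d-1}}\log\mu_{\beta,\ell}(\sigma\in\mc O)&\ge-\tau_\beta\inf_{\mc O}J .
\end{align*}
\end{theorem}

The constant $\tau_\beta$ is given by the variational formula \eqref{tau}. Since isoperimetric regions of small volume in $\bb T$ are balls \cite{MJ}, the theorem has an immediate consequence.

\begin{corollary}
Let $\beta\ge\beta_0$, let $\alpha>0$ be small, and let $B_\alpha$ be a ball of volume $\alpha$. The event that both $\{\sigma=1\}$ and $\{\sigma=-1\}$ have volume at least $\alpha$ has probability
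\[
\exp\{-(\tau_\beta\Per(B_\alpha)+o(1))\ell^{d-1}\}.
\]
Conditionally on this event, the $L^1$ distance from $\sigma$ to the set of translates of $\pm(1-2\,\id_{B_\alpha})$ vanishes in probability as $\ell\to\infty$.
\end{corollary}

Theorem~\ref{t:1} concerns the sign of $\phi_K$. The proof shows that $|\phi_K|$ is close to $1$ on most of the torus, but not that it takes a single limiting value under every conditioning of surface order. That would require a classification of the translation invariant Gibbs states, which we do not prove. Nor do we reach the critical temperature.

\subsection*{Large deviations in the joint limit}

When $\beta$ diverges we can treat the order parameter itself.

\begin{theorem}
\label{t:2}
Let $\beta,\ell\to\infty$ along arbitrary sequences and assume \eqref{K}. Under $\mu_{\beta,\ell}$, the profile $\phi_K(\ell\,\cdot)$ satisfies a large deviation principle in $L^1(\bb T)$ with speed $\beta\ell^{d-1}$ and rate function $C_WJ$. Moreover,
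\begin{equation}
\label{vdw}
\lim_{\beta\to\infty}\tau_\beta/\beta=C_W .
\end{equation}
\end{theorem}

\subsection*{Outline of proofs and organization of the paper}

We add an independent white noise to the field. This does not affect the phase profile. Given the noisy field, $\phi$ is a weakly coupled theory in an external field, whose covariance is controlled by an inequality of Ding, Song, and Sun \cite{DSS}. Bauerschmidt and Dagallier \cite{BD} used this mechanism to prove log-Sobolev inequalities at high temperature. In Section~\ref{sec:3} we use it to show that the noisy field is a quasi-local, ferromagnetic perturbation of white noise. A new screening estimate, Lemma~\ref{l:screen}, makes the locality uniform in the ultraviolet cutoff.

In Section~\ref{sec:4} we write relative entropies as a stochastic control problem, in the spirit of \cite{BG}. We analyze it for large $\beta$ and deduce Peierls estimates of the type used in \cite{BIV,CGW}. The large deviation principle of Theorem~\ref{t:2} follows in Section~\ref{sec:5}.

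At fixed $\beta$, the key property is that the cost of a control is submodular. In Section~\ref{sec:6} this allows us to construct the pure phases as minimal minimizers, an idea taken from \cite{CL}, and to show that the free energy of the torus has no term of surface order. Controls can be cut and pasted along arbitrary sets. The proof of Theorem~\ref{t:1} in Section~\ref{sec:7} is then a $\Gamma$-convergence argument for a nonlocal functional, modeled on \cite{AB}.

\section{Ultraviolet analysis of the noisy field}
\label{sec:3}

Fix $T\ge3$ and set $b=\sqrt{T\beta}$ and $X=b\phi$. In Sections~\ref{sec:3} and~\ref{sec:4}, $\beta$ is large depending on $T$. The constants $c,C$ may depend on $T$ but not on $\eps,\ell,\beta$, and $o(1)$ refers to $\beta\to\infty$, uniformly in $\ell$.

Let $\nu^\eps$ be the probability proportional to $\rme^{-\|X\|^2/2}\mu^\eps_{\beta,\ell}$. It corresponds to the convex potential $W(\phi)+T\phi^2/2$. Set
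\[
P^\eps(h)=\log\nu^\eps\big(\rme^{(h,X)}\big),\qquad m^\eps(h)=\nabla P^\eps(h).
\]
If $\phi$ has law $\mu^\eps_{\beta,\ell}$, the sum $y$ of $X$ and an independent white noise has density proportional to $\rme^{P^\eps(y)}$ with respect to white noise. By the measure with \emph{field} $h$ and \emph{extra mass} $V\ge0$ we mean $\nu^\eps$ tilted by $\exp\{(h,X)-\frac12\int VX^2\}$. For $V=0$ we denote it by $\nu_h$. For $h=0$ its two-point function is $S^V$. We write $S_t$ when $V\equiv t$, and $S=S_0$.

\subsection*{Known results}

We use three facts on the continuum theory. They are insensitive to the convention for the counterterm, which shifts the mass by $O(1/\beta)$.
\begin{itemize}
\item[(A)] Like $\mu^\eps_{\beta,\ell}$, the measure $\nu^\eps$ has a weak limit $\nu^0$ as $\eps\to0$ \cite{GRS,Park,HM}.
\item[(B)] For large $\beta$, that is at weak coupling, $\nu^0$ converges as $\ell\to\infty$ to a Euclidean invariant law on $\mc S'(\bb R^d)$. See \cite{BDW} for $d=2$ and \cite{DHYZ} for $d=3$.
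\item[(C)] For fixed $\ell$ and $T$, the law of $\phi$ under $\nu^0$ satisfies as $\beta\to\infty$ a large deviation principle with speed $\beta$ and rate function $F(v)+\frac T2\|v\|^2-F(0)$ \cite{Bar,KM}.
\end{itemize}

On the lattice we use the Griffiths, FKG, GHS, and Lebowitz inequalities. In particular $S^V$ decreases in $V$, and in zero field $\Cov(X_xX_z,X_w^2)\le2S^V(x,w)S^V(w,z)$. The inequalities of \cite{DSS} carry over to $\phi^4$ models by the approximation of \cite{SG}, as in \cite{BD}. For every extra mass $V$, every real field $h$, and every $k\ge0$, they bound the covariance and the magnetization $m$ by
\begin{equation}
\label{dss}
0\le\Cov_h(X_x,X_z)\le S^V(x,z),\qquad m(h+k)-m(h-k)\le2m(k).
\end{equation}

Let $G=T(-\Delta)^{-1}$ on functions of mean zero, and let $\pi^\eps(s)=\ell^{-d}P^\eps(s)$ for constant fields $s$. Gaussian domination states that
\begin{equation}
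\label{gd}
P^\eps(h+k)\le\int\!\rmd x\,\pi^\eps(h(x))+\frac12(k,Gk)\qquad\text{if }\int k=0 .
\end{equation}
This is what the transfer operator proof of \cite{FSS} gives. There $k$ enters through unitary operators, and H\"older's inequality for Schatten norms, applied in each direction, removes them and replaces $h$ by constants. The bound with $h=0$ holds also for $\mu^\eps_{\beta,\ell}$ in place of $\nu^\eps$.

\subsection*{The two-point function}

Let $\Pi_N$ be the projection on the Fourier modes $|q|\le N$ and $\Pi_N^\perp=1-\Pi_N$.

\begin{lemma}
\label{l:S}
$~$
\begin{itemize}
\item[(i)] $\|S\|_{8/3}\le C$ and $\|S_t\|_1\le(1+t)^{-1}+C(1+t)^{-3/2}$.
\item[(ii)] $S_t(x)\le C|x|^{-3}\exp\{-c\sqrt{1+t}\,|x|\}$ for $t\le\eps^{-2}$. Hence $\int S\,\rme^{c|x|}\le C$.
\item[(iii)] $0\le\Tr\Pi_N^\perp(G-S)\le CN^{-1/2}\ell^d$ for $N\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{(i).} With extra mass $t$, the field $\Phi=X/\sqrt T$ has potential $\frac12(M^2+a_\eps(M))\Phi^2+\frac\lambda4\Phi^4$ for some $M$ with $M^2=T(1+t)-2+O(\lambda M)$. Here we used $|a_\eps(M)-a_\eps(1)|\le C\lambda M$ for $M\ge\frac12$. Let $C_M$ be the Green function on the torus. The estimate of Brydges, Fr\"ohlich, and Sokal \cite{BFS}, see \cite{BD} for the torus, reads after scaling
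\[
M^2\|S_t/T-C_M\|_1+M^{2-d}\|S_t/T-C_M\|_\infty\le C\lambda M^{d-4}.
\]
This gives (i).

\emph{(ii).} By the Lebowitz inequality, $-\partial_tS_t\le S_t*S_t$. For $a\le1/\eps$ let $\delta_t=\int S_t(x)(\cosh(ax_1)-1)$, where $|x_1|\le\ell/2$. Since $S_t$ is even in each coordinate,
\[
-\dot\delta_t\le(2\|S_t\|_1+\delta_t)\delta_t .
\]
Expanding in $1/t$ on the fixed lattice gives $\lim_{t\to\infty}t^2\delta_t=2(\cosh(a\eps)-1)/(T\eps^2)\le a^2$. By (i) and Gronwall's lemma, $\delta_t\le Ca^2(1+t)^{-2}$ as long as $a^2\le c(1+t)$. Hence $\int_{|x|\ge r}S_t\le C\rme^{-c\sqrt{1+t}\,r}$ for $t\le\eps^{-2}$. By interpolation with (i), a bound of the same form holds for the $L^2$ norm of the tail, and thus for $S_t*S_t(x)$ with $|x|=r$. Integrating the Lebowitz inequality,
\[
S_t(x)\le C\eps^{-d}\rme^{-c|x|/\eps}+C\int_t^{\eps^{-2}}\!\rmd s\,\rme^{-c\sqrt{1+s}\,|x|},
\]
which gives (ii).

\emph{(iii).} The lower bound follows from \eqref{gd}. Let $s=S/T$. The skeleton inequalities of \cite{BFS} state that
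\[
\nu^\eps(\Phi_x^3\Phi_0)=3s(0)s(x)-6\lambda\,(s^3*s)(x)+r(x),\qquad 0\le r\le54\lambda^2\,Q*s,
\]
where $Q=s\,(s^2*s^2)$. By Young's inequality, $\|Q\|_1\le\|s\|_2\|s\|_{8/3}^4\le C$. Integration by parts in $\nu^\eps$ yields
\[
(M^2-\Delta)(s-C_M)=O(1)\,s+6\lambda^2(s^3-C_M^3)*s+6\lambda^2\Big(C_M^3*s-s\int C_M^3\Big)-\lambda r .
\]
We have $\|s^3-C_M^3\|_1\le C$. The third term is obtained from $s$ by a Fourier multiplier bounded by $C|q|^{1/4}$, and $\hat s(q)\le C/(1+|q|^2)$ by (i) and \eqref{gd}. The right-hand side is therefore bounded in $L^2$. The Cauchy-Schwarz inequality in Fourier space completes the proof.
\end{proof}

By \eqref{dss}, $0\le P^\eps(h)\le C\|h\|^2$ and $m^\eps$ is uniformly Lipschitz on $L^2$. By convexity and \eqref{gd}, if $\int k=0$ then
\[
(k,m^\eps(h))\le\tfrac12P^\eps(2h)+\tfrac12P^\eps(2k)\le C\|h\|^2+(k,Gk).
\]
Thus $\|m^\eps(h)\|_{H^1}\le C\|h\|$. From (A) we get $P^\eps(h)\to P^0(h)$ and $m^\eps(h)\to m^0(h)$ in $L^2$. From (C) and Varadhan's lemma, for fixed $\ell$ and $\psi\in L^2$, as $\beta\to\infty$,
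\begin{equation}
\label{cl0}
\begin{gathered}
b^{-2}P^0(b\psi)\to p(\psi):=\max_v\Big[(\psi,v)-\frac{\|v\|^2}2-\frac{F(v)-F(0)}T\Big],\\
b^{-1}m^0(b\psi)\to v_\psi\quad\text{in }L^2,
\end{gathered}
\end{equation}
where $v_\psi$ is the maximizer.

\subsection*{Screening}

The bound \eqref{dss} says nothing about distant changes of a white noise field, whose absolute value diverges as $\eps\to0$. The next lemma covers them.

\begin{lemma}
\label{l:screen}
Let $R\ge4$ and let $Q$ be a cube of side $2R$ with integer vertices. Suppose that its unit neighborhood $Q^+$ is embedded in two tori, and let $h,h'$ be fields on these tori that agree on $Q$. Then, for $x$ in the concentric cube of side $R$,
\begin{equation}
\label{screen}
|m^\eps_x(h)-m^\eps_x(h')|\le C\rme^{-cR}\Big(1+\int_{Q^+}\big(|m^\eps(h)|+|m^\eps(h')|\big)\Big).
\end{equation}
\end{lemma}

\begin{proof}
We observe the field near $\partial Q$ with growing precision, which creates a large mass there. Let $r(z)=\dist(z,Q^{\rm c})$. Set $V(z)=r(z)^{-4}\wedge\eps^{-1}$ if $z\in Q$ and $r(z)\le1$, and $V(z)=0$ otherwise. Sample $X$ from $\nu_h$ and let
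\[
Y_s(z)=(s\wedge V(z))X_z+B'_{s\wedge V(z)}(z),
\]
with $B'$ an independent cylindrical Brownian motion. Given $Y$ up to time $s$, the law of $X$ has extra mass $s\wedge V$ and field $h+Y_s$. Let $M_s$ be its mean. By the innovation theorem, see e.g.\ \cite{EM},
\[
Y_\infty(z)=B_{V(z)}(z)+\int_0^{V(z)}\!\rmd s\,M_s(z)
\]
for a cylindrical Brownian motion $B$. Moreover, $M$ is a martingale whose diffusion coefficient is the conditional covariance. By \eqref{dss}, $\E|M_s(z)|\le|m^\eps_z(h)|+\|S\|\sqrt s$.

Condition also on $X$ outside $Q$. The law of $X$ in $Q$ is then the one with Dirichlet boundary conditions, extra mass $V$, and field $h+Y_\infty+f$, where $f(z)=(T\eps^2)^{-1}\sum X_{z'}$ and the sum is over the neighbors $z'\notin Q$ of $z$. Denote by $\tilde m$ the magnetization of this Dirichlet model, as a function of the field, and by $\tilde S$ its two-point function. Then $m^\eps_x(h)=\E\,\tilde m_x(h+Y_\infty+f)$, and \eqref{dss} gives
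\begin{multline}
\label{scr2}
|m^\eps_x(h)-\E\,\tilde m_x(h+B_V)|\\
\le C\int_Q\!\rmd z\,\tilde S(x,z)\Big[V(z)|m^\eps_z(h)|+V(z)^{3/2}+\E|f(z)|\Big].
\end{multline}
The quantity $\E\,\tilde m_x(h+B_V)$ depends only on $h|_Q$, and not on the torus. It remains to bound the right-hand side.

Let $r=r(z)\vee\eps^{1/4}$. Since $\E|X_{z'}|\le|m^\eps_{z'}(h)|+C\eps^{-d/2}$, all the coefficients in the bracket are at most $Cr^{-C}$. As $\tilde S(x,z)\le S(x-z)\le C\rme^{-cR}$, it suffices to prove $\tilde S(x,z)\le C\rme^{-c/r}$ for $r\le\frac12$ and take the geometric mean.

Set $t=(2r)^{-4}$ and $A=\{w\in Q\colon r(w)>2r\}$. For $s\in[0,t]$, let $S^{(s)}$ be the two-point function on the torus with extra mass $s$ on $A$ and $t$ elsewhere. By the Griffiths and Lebowitz inequalities, $\tilde S\le S^{(0)}$ and
\[
-\partial_sS^{(s)}(z,x')\le\int_A\!\rmd w\,S^{(s)}(z,w)S_s(w-x').
\]
Gronwall's lemma for $\max_AS^{(s)}(z,\cdot)$ and Lemma~\ref{l:S} give
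\[
\tilde S(x,z)\le\exp\Big\{\int_0^t\!\rmd s\,\|S_s\|_1\Big\}\max_{|w|\ge r}S_t(w)\le Cr^{-7}\rme^{-c/r}. \qedhere
\]
\end{proof}

For constant fields, \eqref{cl0} and \eqref{screen} show that $(\pi^0)'(bs)/b\to v_s$ uniformly in $\ell$. Moreover $v_s/s\to0$ as $s\to\infty$, and $(\pi^0)'$ is concave on $\bb R_+$ by the GHS inequality. With $p_*(s)=\ell^{-d}p(s)$, it follows that
\begin{equation}
\label{pi}
b^{-2}\pi^0(bs)\le p_*(s)+o(1)(1+s^2),\qquad s\in\bb R .
\end{equation}

\subsection*{White noise fields}

Let $\gamma$ be the law of a white noise $\xi$ on $\bb T_\ell$. Let $\rho$ be the law of $y=b\phi+\xi$, where $\phi$ has law $\mu_{\beta,\ell}$ and is independent of $\xi$. From now on $S$ also denotes the limit of the lattice two-point functions.

\begin{proposition}
\label{p:P}
There is a function $P$, defined on a set of full $\gamma$-measure that is invariant under shifts by $L^2$, such that $\rho\propto\rme^P\gamma$. The map $k\mapsto P(y+k)$ is convex on $L^2$, and its gradient $m(y+k)$ has the following properties.
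\begin{itemize}
\item[(i)] $m$ is odd and translation covariant, and $\E\,m_x(\xi)^2\le C$.
\item[(ii)] $0\le m(y+k)-m(y)\le S*k$ for $k\ge0$.
\item[(iii)] $(k,m(y+k)-m(y))\le Cb\|k\|_1+\frac14\|k\|^2$ for all $k\in L^2$.
\item[(iv)] If the white noises $\xi,\xi'$ on two tori agree on $Q$, then almost surely \eqref{screen} holds for $m(\xi+k)$ and $m(\xi'+k')$, for all $k,k'\in L^2$ that agree on $Q$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $\ell$. Let $A$ be a real even Fourier multiplier with $|A|\le1$, assumed to be smoothing if $\eps=0$. Set
\[
\zeta=A\Pi_N^\perp\xi,\qquad c_N=\tfrac12\Tr(A^2\Pi_N^\perp G),\qquad L=\exp\{P^\eps(h+\zeta)-P^\eps(h)-c_N\}.
\]
We claim that as $N\to\infty$, uniformly in $\eps\ge0$, in $A$, and in $h$ in bounded subsets of $L^2$,
\begin{equation}
\label{high}
\E(L-1)^2+\E\|L\,m^\eps(h+\zeta)-m^\eps(h)\|^2\to0 .
\end{equation}
Let $R=\|A\Pi_N^\perp X\|^2-2c_N$. Averaging \eqref{gd} over a Gaussian $k$, for each $s>0$ and large $N$,
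\[
\log\nu^\eps(\rme^{sR})\le Cs^2\Tr(\Pi_N^\perp G^2)\to0 .
\]
Also $\nu^\eps(R)\to0$ by Lemma~\ref{l:S} (iii). Hence $\nu^\eps(\rme^R-1-R)\to0$, so that $\rme^R\to1$ in every $L^p(\nu^\eps)$, $p<\infty$. The same holds for the variable $R'$ defined with $(X+X')/\sqrt2$ in place of $X$, where $X'$ is an independent copy. The left-hand side of \eqref{high} equals
\[
\nu_h\otimes\nu_h\Big(\big(1+(X,X')\big)\big(\rme^{R'}-2\rme^{R/2}+1\big)\Big).
\]
The density of $\nu_h$ is bounded in every $L^p(\nu^\eps)$, and $(X,X')$ has second moment $\ell^d\|S\|^2$ under $\nu^\eps\otimes\nu^\eps$. This proves \eqref{high}.

By oddness, \eqref{dss}, and the Gaussian Poincar\'e inequality, $\E\,m^\eps_x(A\xi)^2\le\|S\|^2$. Apply \eqref{high} conditionally on $\Pi_N\xi$. For $y=\xi+k$ with $k\in L^2$ fixed, we find that $P^0(\Pi_Ny)-\frac12\Tr\Pi_NG$ and $m^0(\Pi_Ny)$ are Cauchy in probability. Along a subsequence they converge almost surely for a dense set of $k$, hence for all $k$ because $m^0$ is Lipschitz. This defines $P$ and $m$.

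Take as lattice noise the averages of $\xi$ over the cubes of side $\eps$. By \eqref{high} again, in probability,
\begin{equation}
\label{conv}
\begin{gathered}
P^\eps(\xi+k)-\tfrac12\Tr G\to P(\xi+k),\qquad m^\eps(\xi+k)\to m(\xi+k)\qquad(\eps\to0),\\
m^0(\vartheta_r*\xi+k)\to m(\xi+k)\qquad(r\to0).
\end{gathered}
\end{equation}
Here and below $\vartheta_r=r^{-d}\vartheta(\cdot/r)$, with $\vartheta$ a smooth radial probability density supported in the unit ball. Thus (i), (ii), and (iv) follow from their lattice versions.

For (iii), both $m^\eps(y)$ and $m^\eps(y+k)$ lie between $m^\eps(y-k_-)$ and $m^\eps(y+k_+)$. By \eqref{dss} they differ by at most $2m^\eps(|k|/2)\le2m^\eps(s+|k|/2)$, for any constant $s>0$. By the GHS inequality,
\[
(k,m^\eps(y+k)-m^\eps(y))\le2(\pi^\eps)'(s)\|k\|_1+s^{-1}(\pi^\eps)'(s)\|k\|^2 .
\]
It suffices to take for $s$ a large multiple of $b$.

Finally, by \eqref{conv}, $\rho\propto\rme^P\gamma$ once the lattice densities of $y$ are shown to be uniformly integrable. Fix $N$ large. By tightness of $\mu^\eps_{\beta,\ell}$, the event $\|\Pi_NX\|>M$ has uniformly small probability when $M$ is large. The contribution of its complement to the density of $y$ has second moment at most $C_{M}Z_\eps^{-2}\,\nu^\eps\otimes\nu^\eps(\rme^{R'})$, where $A=1$ and $Z_\eps=\nu^\eps(\rme^{(\|X\|^2-\Tr G)/2})$. By Jensen's inequality and Lemma~\ref{l:S} (iii), $Z_\eps$ is bounded below.
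\end{proof}

Let now $\xi$ be a white noise on $\bb R^d$ and $k$ a random field with $\sup_x\E\,k(x)^2<\infty$. Restrict $\xi+k$ to a centered cube of side $\ell$, regarded as a torus. By (i), (ii), and (iv), $m_x(\xi+k)$ converges in mean square as $\ell\to\infty$, exponentially fast. We keep the notation $m_x(\xi+k)$ for the limit, which satisfies (ii) with the infinite volume $S$.

\begin{lemma}
\label{l:cov}
On $\bb R^d$, the map $m$ commutes with all Euclidean motions.
\end{lemma}

\begin{proof}
By (ii) we may take $k$ deterministic with compact support. The same construction applies to $\vartheta_r*\xi+k$, with a rate uniform in $r$. By \eqref{conv} it thus suffices to treat this field. It is a function, so by \eqref{dss} it can be cut off outside a large ball with a small error. For a compactly supported function, the limit as $\ell\to\infty$ is the gradient of the logarithmic Laplace transform of the Euclidean invariant measure in (B).
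\end{proof}

\section{Small noise analysis of the control problem}
\label{sec:4}

A \emph{control} on $\bb T_\ell$ or $\bb R^d$ is a pair $(B,u)$, where $(B_t)_{t\in[0,1]}$ is a cylindrical Brownian motion in some filtration and $u_t(x)$ is progressively measurable. The filtration may be larger than that of $B$. We write
\[
\xi=B_1,\qquad U=\int_0^1\!\rmd t\,u_t,\qquad y=\xi+U,\qquad|u|_x^2=\E\int_0^1\!\rmd t\,u_t(x)^2 .
\]
The control is \emph{bounded} if $\sup_x|u|_x<\infty$. On $\bb R^d$ we use only bounded controls, and on $\bb T_\ell$ we require $\int|u|_x^2<\infty$. Countably many controls can be realized with the same $B$ by making them conditionally independent given $B$. As in the Yamada-Watanabe theorem, $B$ remains a Brownian motion in the joint filtration.

Define the energy density
\[
e_x(u)=\frac12|u|_x^2-\E\Big[U(x)\int_0^1\!\rmd s\,m_x(\xi+sU)\Big].
\]
On $\bb T_\ell$, the energy and the excess energy are
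\[
\mc E_\ell(u)=\int e_x(u)=\frac12\int|u|^2_x-\E\big[P(\xi+U)-P(\xi)\big],\qquad D(u)=\mc E_\ell(u)-\inf\mc E_\ell .
\]
By Proposition~\ref{p:P} (i) and (iii),
\begin{equation}
\label{coer}
\int|u|_x^2\le C\big(\beta\ell^d+D(u)\big).
\end{equation}

F\"ollmer's formula, see \cite{Lehec}, states that the relative entropy $\Ent(\rho'|\gamma)$ is the minimum of $\frac12\int|u|_x^2$ over the controls for which $y$ has law $\rho'$. For the optimal control, the \emph{F\"ollmer control} of $\rho'$, the process $B_t+\int_0^tu$ is a Brownian bridge given its endpoint. Applying this and \eqref{coer} to $\rho(\,\cdot\,|\,|P|\le n)$ shows that $\Ent(\rho|\gamma)<\infty$. Consequently,
\begin{equation}
\label{ent}
\Ent(\text{law of }y\,|\,\rho)\le D(u),
\end{equation}
with equality for the F\"ollmer control of any law with bounded density with respect to $\rho$.

\begin{lemma}
For controls $u,u'$ on $\bb T_\ell$ with the same noise,
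\begin{gather}
\label{sub}
D(u\wedge u')+D(u\vee u')\le D(u)+D(u'),\\
\label{mid}
\frac18\int|u-u'|_x^2\le D(u)+D(u')+Cb\,\E\|U-U'\|_1,\\
\label{semi}
D(u')\le2D(u)+\int|u-u'|_x^2 .
\end{gather}
For controls bounded by $M\ge1$, on tori or on $\bb R^d$,
\begin{equation}
\label{loc1}
|e_x(u)-e_x(u')|\le M\int\!\rmd z\,S(x-z)|u-u'|_z
\end{equation}
if they have the same noise and $u(x)=u'(x)$, and
\begin{equation}
\label{loc2}
|e_x(u)-e_x(u')|\le CM^2\rme^{-cR}
\end{equation}
if $(B,u)$ and $(B',u')$ have the same law on the cube of side $R$ centered at $x$.
\end{lemma}

\begin{proof}
The quadratic terms on the two sides of \eqref{sub} are equal. With $k_\pm=\int\rmd t\,(u_t-u'_t)_\pm$, the claim reduces to $P(y+k_++k_-)+P(y)\ge P(y+k_+)+P(y+k_-)$, which holds because $m$ is increasing. Next, by convexity of $P$,
\begin{multline*}
\mc E_\ell(u)+\mc E_\ell(u')-2\mc E_\ell\big(\tfrac{u+u'}2\big)\\
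\ge\frac14\int|u-u'|_x^2-\frac12\E\big(U-U',m(\xi+U)-m(\xi+U')\big),
\end{multline*}
and Proposition~\ref{p:P} (iii) gives \eqref{mid}. Convexity also gives $\mc E_\ell(u')+\mc E_\ell(2u-u')\le2\mc E_\ell(u)+\int|u-u'|_x^2$, whence \eqref{semi}. The last two bounds follow from Proposition~\ref{p:P} (i), (ii), and (iv).
\end{proof}

\subsection*{The classical limit}

\begin{lemma}
\label{l:noise}
We have $\E P^\eps(\xi)\ge\frac12\Tr S-C\ell^d$. Moreover, for fixed $\ell$ and $\psi\in L^2$, $b^{-2}\E[P(\xi+b\psi)-P(\xi)]\to p(\psi)$ as $\beta\to\infty$.
\end{lemma}

\begin{proof}
We work on the lattice and claim that
\begin{equation}
\label{two}
\tfrac12\Tr\Cov_h-C(\ell^d+\ell^{d/2}\|h\|)\le\E P^\eps(\xi+h)-P^\eps(h)\le\tfrac12\Tr S .
\end{equation}
The upper bound follows from It\^o's formula and \eqref{dss}. For the lower bound, sample $X$ from $\nu_h$, let $\bar X=X-m^\eps(h)$, and let $y$ be the sum of $\bar X$ and an independent white noise. As in the proof of Lemma~\ref{l:screen}, $y=\xi+U$ with $\xi$ a white noise and $\E\|U\|^2\le\ell^d\|S\|^2$. The density of $y$ is $g(y)=\nu_h(\rme^{(y,\bar X)-\|\bar X\|^2/2})$. Let $f(y)=\log\nu_h(\rme^{(y,\bar X)})$. Then
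\[
f(y)-\log g(y)=\log\E\big[\rme^{\|\bar X\|^2/2}\,\big|\,y\big].
\]
By Jensen's inequality and $\E\log g(y)\ge0$, we get $\E f(y)\ge\frac12\Tr\Cov_h$. Finally, $f(\xi)\ge f(y)-(\nabla f(y),U)$ and $\E\|\nabla f(y)\|^2\le C(\ell^d+\|h\|^2)$. This proves \eqref{two}, and $h=0$ gives the first statement.

Let $P^\eps_t$ be the analogue of $P^\eps$ with extra mass $t$. In any field, the mean of $\|X\|^2$ decreases with $t$. In zero field it decreases at rate at most $C\ell^d$, by the Lebowitz inequality. Differentiating $P_t^\eps$ in $t$, we obtain
\[
\Tr\Cov_h-\Tr S\ge\frac2t\big(P^\eps(h)-P_t^\eps(h)\big)-Ct\ell^d-\|m^\eps(h)\|^2 .
\]
Take $h=b\psi$, divide by $b^2$, and let $\eps\to0$, $\beta\to\infty$, and $t\to0$ in this order. By \eqref{cl0} and its analogue with extra mass $t$, the right-hand side tends to $\|v_\psi\|^2-\|v_\psi\|^2=0$. The second statement now follows from \eqref{two}, \eqref{conv}, and \eqref{cl0}.
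\end{proof}

Set
\[
F_T(\psi)=\min_v\Big[F(v)+\frac T2\|\psi-v\|^2\Big],\qquad e^{\rm cl}_x(\psi)=\frac{\psi(x)^2}2-\psi(x)\int_0^1\!\rmd s\,v_{s\psi}(x).
\]
Then $T\int e^{\rm cl}_x(\psi)=\frac T2\|\psi\|^2-Tp(\psi)=F_T(\psi)-W(0)\ell^d$. A \emph{cell} is a closed unit cube with integer vertices.

\begin{proposition}
\label{p:cl}
$~$
\begin{itemize}
\item[(i)] Uniformly over cells $Q$ and deterministic $\psi$ with $\|\psi\|_\infty+\|\nabla\psi\|_\infty\le3$, the constant control $b\psi$ satisfies $\int_Qe_x(b\psi)=b^2\int_Qe_x^{\rm cl}(\psi)+o(\beta)$.
\item[(ii)] We have $\inf\mc E_\ell=-\beta(W(0)+o(1))\ell^d$ and, for every control on $\bb T_\ell$,
\[
D(u)\ge\frac12\E\int_0^1\!\rmd t\,\|u_t-U\|^2+(1-o(1))\beta\,\E F_T(U/b)-o(\beta)\ell^d .
\]
\end{itemize}
\end{proposition}

\begin{proof}
On a fixed torus, Lemma~\ref{l:noise} and convexity give $b^{-1}\E\,m(\xi+b\psi)\to v_\psi$ weakly in $L^2$. The convergence is uniform on compact sets of $\psi$ and of test functions, because $m$ is Lipschitz. Replacing $\bb T_\ell$ by a torus of side $R$ around $Q$ changes $e_x(b\psi)$ by $O(b^2\rme^{-cR})$, by \eqref{loc2}. The same holds for $b^2e_x^{\rm cl}(\psi)$ by the maximum principle. This proves (i).

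For (ii), let $v=v_\psi$ and $h=v+W'(v)/T$, so that $\psi=h-\Delta v/T$. Then
\[
\|h\|^2+\|\Delta v/T\|^2\le\|\psi\|^2,\qquad p(\psi)=\int p_*(h)+\frac{\|\nabla v\|^2}{2T}.
\]
Apply \eqref{gd} to the sum of $\Pi_1\xi+bh$ and $\Pi_1^\perp\xi-b\Delta v/T$, and let $\eps\to0$. Almost surely, for all $\psi$,
\[
P(\xi+b\psi)-P(\xi)\le Z+\int\pi^0(\Pi_1\xi+bh)+b\|G\Pi_1^\perp\xi\|\,\|\psi\|+\frac{b^2}{2T}\|\nabla v\|^2 .
\]
Here $Z$ is the limit of the variables $\frac12(\xi,G\Pi_1^\perp\xi)-P^\eps(\xi)$, which have variance bounded in $\eps$. By Lemmata~\ref{l:noise} and~\ref{l:S} (iii), $\E Z\le C\ell^d$. Using \eqref{pi} and $(\pi^0)''\le C$, for $\psi=U/b$ we get
\[
\E[P(\xi+U)-P(\xi)]\le b^2\,\E\,p(\psi)+o(\beta)(\ell^d+\E\|\psi\|^2).
\]
Since $\|\psi\|^2\le C(\ell^d+F_T(\psi))$, this bounds $\mc E_\ell(u)$ from below. The matching upper bound on $\inf\mc E_\ell$ is (i) with $\psi=1$.
\end{proof}

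\subsection*{Peierls estimates}

Let $g(s)=1-s^2$ for $|s|\le1$ and $g(s)=2(|s|-1)$ otherwise, so that $g$ is $2$-Lipschitz and $g^2\le2W$. Set
\[
\bar y=b^{-1}\vartheta_r*y,\qquad\mathfrak h(f)=\tfrac12|\nabla f|^2+\tfrac12g(f)^2+r^4|\nabla^2f|^2 .
\]

\begin{lemma}
\label{l:cell}
For each $\eta\in(0,\frac14)$ there are $r$ and $T$ such that, for every union of cells $A$,
\[
\log\rho\Big(\exp\Big\{(1-\eta)\beta\int_A\mathfrak h(\bar y)\Big\}\Big)\le o(\beta)|A| .
\]
\end{lemma}

\begin{proof}
The functional $N(f)=(\int\mathfrak h(f))^{1/2}$ is Lipschitz on $H^2$, and $N(\vartheta_r*v)\le(1+Cr)F(v)^{1/2}$. Hence, for $y=\xi+b\psi$ and every $v$,
\[
N(\bar y)\le(1+Cr)F(v)^{1/2}+C_r\|\psi-v\|+Cb^{-1}\|\vartheta_r*\xi\|_{H^2},
\]
with constants independent of $T$. Choosing $r$ small and then $T$ large,
\[
(1-\tfrac\eta2)N(\bar y)^2\le(1-\tfrac\eta4)F_T(\psi)+Cb^{-2}\|\vartheta_r*\xi\|_{H^2}^2 .
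\]
By the Gibbs variational principle, the equality case of \eqref{ent}, and Proposition~\ref{p:cl} (ii), $\log\rho(\exp\{(1-\frac\eta2)\beta N(\bar y)^2\})\le o(\beta)\ell^d$.

The measure $\rho$ is translation invariant and reflection positive. Tile $\bb T_\ell$ by cubes $Q$ of side $\frac12$, and let $Q^-$ be the part of $Q$ at distance more than $r$ from $\partial Q$. The chessboard estimate \cite{FILS} gives
\[
\log\rho\Big(\exp\Big\{(1-\tfrac\eta2)\beta\sum_{Q\cap A\ne\emptyset}\int_{Q^-}\mathfrak h(\bar y)\Big\}\Big)\le o(\beta)|A| .
\]
The average of the sum over the shifts of the tiling is at least $(1-4r)^d\int_A\mathfrak h(\bar y)$. We conclude by Jensen's inequality.
\end{proof}

Fix also $\kappa\in(0,1)$. Constants may now depend on $\eta$ and $\kappa$. Let
\[
\Psi(s)=\int_0^sg\,\id_{(-1+\kappa,1-\kappa)},\qquad w=\Psi(\bar y)/\Psi(1).
\]
Then
\begin{equation}
\label{w}
\Psi(1)|\nabla w|\le\mathfrak h(\bar y),\qquad|\bar y-w|^2\le2\mathfrak h(\bar y),\qquad(|\bar y|-1)^2\le2\mathfrak h(\bar y).
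\end{equation}
Since $H^2\subset L^\infty$, there is $c_0>0$ such that $|\bar y|>1-\kappa$ on each cell where $\int\mathfrak h(\bar y)<c_0$. Call the other cells \emph{bad}. By Lemma~\ref{l:cell}, for some $c_1>0$ and large $\beta$,
\begin{equation}
\label{bad}
\rho\Big(\exp\Big\{(1-2\eta)\beta\int_A\mathfrak h(\bar y)\Big\}\,;\ \text{all cells of $A$ are bad}\Big)\le\rme^{-c_1\beta|A|}.
\end{equation}

\begin{lemma}
\label{l:fill}
For $1\le K\le\ell/4$ there is a random Lipschitz function $\tilde w$ such that, with $\theta=cK^{-1/2}$, for every union of cells $A$ with $K$-neighborhood $A^+$,
\begin{align*}
\log\rho\Big(\exp\Big\{(1-2\eta)\beta\Psi(1)\int_A|\nabla\tilde w|\Big\}\Big)&\le|A|\exp\{-c\beta K^{1/4}\},\\
\log\rho\Big(\exp\Big\{\theta\beta\int_A|w-\tilde w|\Big\}\Big)&\le\theta|A^+|\rme^{-c\beta}.
\end{align*}
\end{lemma}

\begin{proof}
Call a connected component $\Gamma$ of the union of bad cells \emph{small} if $|\Gamma|\le K^{1/4}$, and \emph{large} otherwise. The function $w$ is locally constant near $\partial\Gamma$. For small $\Gamma$ we thus have $\id_\Gamma\nabla w=\nabla w_\Gamma$, where $|w_\Gamma|\le2$ and $w_\Gamma$ vanishes outside the smallest box containing $\Gamma$. In particular $\|w_\Gamma\|_1\le2|\Gamma|^d$. Set $\tilde w=w-\sum_{\Gamma\text{ small}}w_\Gamma$. Its gradient equals $\nabla w$ on the large components and vanishes elsewhere.

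There are at most $C^n$ connected sets of $n$ cells containing a given cell. The first bound follows from \eqref{w} and \eqref{bad} by summing over the families of large components that meet $A$. For the second one, expand $\prod_\Gamma[1+(\rme^{2\theta\beta|\Gamma|^d}-1)]$, where the product runs over the small components whose box meets $A$. Since $2\theta|\Gamma|^d\le c_1|\Gamma|/2$, by \eqref{bad} the logarithm of its mean is at most
\[
C|A^+|\sum_{n\ge1}C^n\,\theta\beta n^d\,\rme^{-c_1\beta n/2}. \qedhere
\]
\end{proof}

A \emph{$K$-window} is a cube of side $4K$. It is \emph{good} if the integral over it of either $|\bar y-1|$ or $|\bar y+1|$ is at most $K^d/10$. In that case, the averages of $\bar y$ over all its subcubes of side at least $K$ are within $\frac1{10}$ of the same sign.

\begin{proposition}
\label{p:peierls}
Let $\beta$ be large, $1\le K\le K'\le\ell/4$, and let $u$ be a control on $\bb T_\ell$. Among $N$ disjoint $K$-windows, the expected number of those that are not good is at most $K^{1-d}D(u)+N\rme^{-K}$. If $D(u)\le\beta\ell^d$, then
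\begin{equation}
\label{chain}
\frac1{\ell^d}\int\!\rmd x\,\bb P\Big(\Big|\frac{|U_K(x)|}b-1\Big|>\frac15\ \text{ or }\ U_K(x)U_{K'}(x)\le0\Big)\le C\Big(\frac1K+\frac{K'D(u)}{\ell^d}\Big).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{w} and the Poincar\'e inequality, on a window that is not good
\[
\int\big(K|\nabla\tilde w|+|w-\tilde w|+\mathfrak h(\bar y)\big)\ge cK^d .
\]
Sum this over $n$ given disjoint windows and use Lemmata~\ref{l:cell} and~\ref{l:fill}. The $\rho$-probability that none of them is good is at most $3\rme^{-c\beta nK^{d-1}}\le\rme^{-2nK^{d-1}}$. If $\mc N$ counts the windows that are not good, it follows that $\log\rho(\exp\{K^{d-1}\mc N\})\le N\rme^{-K}$. The entropy inequality and \eqref{ent} give the first claim.

Averaging over translations, a uniformly placed $K$-window fails to be good with probability at most $CKD(u)\ell^{-d}+\rme^{-K}$. Sum this over the scales $2^jK\le K'$. To pass from $\bar y$ to $U$, note that by \eqref{coer}
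\begin{equation}
\label{yU}
\E\|\bar y_K-U_K/b\|^2\le C\ell^d/K,
\end{equation}
and likewise for $K'$. This proves \eqref{chain}.
\end{proof}

We finally return to $\phi$. Let $\mathbf P$ be the joint law of $(\phi,y)$. We shall use two kinds of pairs $(\mathbf Q,u)$ in which $y$ has the same law under $\mathbf Q$ and under the control $u$.

For upper bounds, $\mathbf Q=\mathbf P(\cdot|\mc A)$ for an event $\mc A$, $u$ is the F\"ollmer control of the law of $y$, and $H=-\log\mathbf P(\mc A)$. For lower bounds, $u$ is given, $\phi$ is sampled from $\mathbf P(\cdot|y)$, and $H=D(u)$.

In both cases $D(u)\le H$ and $\Ent(\mathbf Q|\mathbf P)\le H$. In particular, for any event $\mc B$,
\begin{equation}
\label{lb}
-\log\mathbf P(\mc B)\le(H+1)/\mathbf Q(\mc B).
\end{equation}
By F\"ollmer's formula, under $\mathbf Q$ the field $y-b\phi$ is a white noise plus a field of mean square norm at most $2H$. Together with \eqref{yU}, for $H\le\beta\ell^d$ this gives
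\begin{equation}
\label{phiy}
\E_{\mathbf Q}\|\phi_K-\bar y_K\|^2\le C\big(\ell^d/K+H/\beta\big).
\end{equation}

\section{Large deviation principle in the joint limit}
\label{sec:5}

Here we prove Theorem~\ref{t:2}, except for \eqref{vdw}, which is deferred to the end of the paper.

\subsection*{Upper bound}

Let $\mc C$ be closed and condition on $\mc A=\{\phi_K(\ell\,\cdot)\in\mc C\}$. We may pass to a subsequence along which $H/(\beta\ell^{d-1})$ has a finite limit $a$. Fix $\eta$ and $\kappa$, and take $\tilde w$ from Lemma~\ref{l:fill} with $\ell/4$ in place of $K$. By the entropy inequality and Lemmata~\ref{l:cell} and~\ref{l:fill},
\begin{gather*}
\E_{\mathbf Q}\int\big(\mathfrak h(\bar y)+|w-\tilde w|\big)=o(\ell^d),\\
(1-2\eta)\Psi(1)\,\E_{\mathbf Q}\int|\nabla\tilde w|\le(a+o(1))\ell^{d-1}.
\end{gather*}
The laws of $\tilde w(\ell\,\cdot)$ are therefore tight in $L^1(\bb T)$. Let $f$ be a subsequential limit in law. By \eqref{w}, $|f|=1$ and $\bar y(\ell\,\cdot)$ converges to $f$ as well. So does $\phi_K(\ell\,\cdot)$, by \eqref{K} and \eqref{phiy}. Hence $f\in\mc C$ almost surely, and by lower semicontinuity
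\[
a\ge(1-2\eta)\,2\Psi(1)\,\E J(f)\ge(1-2\eta)\,2\Psi(1)\inf_{\mc C}J .
\]
Since $2\Psi(1)\to C_W$ as $\kappa\to0$, the upper bound follows.

\subsection*{Lower bound}

Let $u^\uparrow$ be the F\"ollmer control of $\rho(\,\cdot\,|\int y>0)$, and let $u^\downarrow$ be its image under the change of sign. Their laws are translation invariant and their excess energy is $\log2$. Their energy density is thus a constant $\bar e=-\beta(W(0)+o(1))$.

The argument above with $a=0$ shows that $\ell^{-d}\int\bar y\to1$ in probability under $u^\uparrow$, so that $\varliminf\E U^\uparrow(x)/b\ge1$. By Proposition~\ref{p:cl} (ii), $|u^\uparrow|_x^2\le(1+o(1))b^2$. Therefore
\begin{equation}
\label{close}
|u^\uparrow-b|_x=|u^\downarrow+b|_x=o(b).
\end{equation}

Let $E\subset\bb T$ be smooth and $f=2\,\id_E-1$. For large $R$ choose a profile $q_R\colon\bb R\to[-1,1]$ with $|q_R'|\le2$, equal to $\sign s$ for $|s|\ge R/2$, whose one-dimensional energy tends to $C_W$ as $R\to\infty$. Let $\psi$ be $q_R$ composed with the signed distance from $\ell\partial E$, and let $A$ be the union of the cells within distance $R$ of $\ell\partial E$. Define $u=b\psi$ on $A$, $u=u^\uparrow$ on $\ell E\setminus A$, and $u=u^\downarrow$ elsewhere. By \eqref{loc1} and \eqref{close},
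\[
\int_A|e_x(u)-e_x(b\psi)|+\int_{A^{\rm c}}|e_x(u)-\bar e|\le\beta\ell^{d-1}\big(C\rme^{-cR}+o(1)\big).
\]
By the maximum principle, $\int_{A^{\rm c}}|Te_x^{\rm cl}(\psi)+W(0)|\le C\rme^{-cR}\ell^{d-1}$. Since $F_T\le F$ and $|A|\le CR\ell^{d-1}$, Proposition~\ref{p:cl} (i) gives
\[
D(u)=\log2+\int(e_x(u)-\bar e)\le\beta F(\psi)+\beta\ell^{d-1}\big(C\rme^{-cR}+o(1)\big).
\]
By \eqref{close}, \eqref{yU}, and \eqref{phiy}, $\phi_K(\ell\,\cdot)\to f$ in $\mathbf Q$-probability. Using \eqref{lb} and letting $R\to\infty$, we obtain the lower bound $-C_WJ(f)$ for every neighborhood of $f$. Sets of finite perimeter are $L^1$ limits of smooth sets with converging perimeters \cite{AFP}, so the proof is complete. \qed

\section{The pure phases}
\label{sec:6}

From now on $\eta=\frac18$ and $\kappa=\frac12$ in Section~\ref{sec:4}, which fixes $r$ and $T$. We fix $\beta$ large, and constants may depend on it.

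A control on $\bb R^d$ is \emph{stationary} if the law of $(B,u)$ is translation invariant. Its energy density is a constant $e(u)$. Let $e_0$ be the infimum of $e(u)$ over such controls.

Given a bounded control and a cube $Q$ of side $L$, we can fill $\bb R^d$ with independent copies of $(B,u)|_Q$ and apply a uniform random shift. We call this \emph{tiling}. By \eqref{loc2}, it produces a stationary control with energy density $L^{-d}\int_Qe_x(u)+O(1/L)$. Conversely, a stationary control restricted to a cube of side $\ell$ is a control on $\bb T_\ell$ with energy $\ell^de(u)+O(\ell^{d-1})$. The F\"ollmer control of $\rho$ is translation invariant, hence bounded uniformly in $\ell$ by \eqref{coer}. It follows that
\[
\lim_{\ell\to\infty}\ell^{-d}\inf\mc E_\ell=e_0 .
\]
Consequently \eqref{coer}, \eqref{sub}, \eqref{mid}, and \eqref{chain} hold per unit volume for jointly stationary controls, with $e(u)-e_0$ in place of $\ell^{-d}D(u)$.

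A sequence of stationary controls $u^n$ is \emph{minimizing} if $e(u^n)\to e_0$. It is \emph{positive} if in addition
\[
\lim_{K\to\infty}\varlimsup_{n\to\infty}\bb P(U^n_K(0)<0)=0 .
\]
Positive sequences exist. Indeed, tile the F\"ollmer control of $\rho(\,\cdot\,|\int y>0)$ and use Proposition~\ref{p:peierls} with $K'=\ell/4$. Let $\mathfrak m$ be the infimum of $\varliminf_n\E U^n(0)$ over all positive sequences.

\begin{proposition}
\label{p:phase}
There is a stationary control $u^+$ with $e(u^+)=e_0$ and $\E U^+(0)=\mathfrak m>0$, which is a function of $B$ and commutes with all Euclidean motions. The control $u^-(B)=-u^+(-B)$ satisfies $e(u^-)=e_0$ and $u^-\le u^+$.
\end{proposition}

\begin{proof}
By \eqref{chain} with $K'\to\infty$, every positive sequence satisfies $\varlimsup_n\bb P(U_K^n(0)<0)\le C/K$. A diagonal argument then gives a positive sequence with $\E U^n(0)\to\mathfrak m$. Call such a sequence \emph{optimal}.

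Let $u^n$ and $\hat u^n$ be optimal and conditionally independent given $B$. By \eqref{sub}, their minimum and maximum are minimizing. By \eqref{chain}, except with probability $C/K+o(1)$, the $K$-average associated with the minimum is at least $(\frac45+\frac45-\frac65)b>0$. So the minimum is a positive sequence. By the definition of $\mathfrak m$,
\[
\E\int_0^1\!\rmd t\,|u_t^n-\hat u_t^n|=\E U^n+\E\hat U^n-2\,\E\int_0^1\!\rmd t\,(u_t^n\wedge\hat u_t^n)\to0 .
\]
By \eqref{mid}, $|u^n-\hat u^n|_x\to0$. Applied to subsequences, this shows that $u^n$ is Cauchy. Let $u^+$ be its limit. The constant sequence $u^+$ is optimal, so $u^+$ coincides with a conditionally independent copy of itself. It is therefore a function of $B$. By Lemma~\ref{l:cov}, its image under a Euclidean motion is again optimal, hence equal to $u^+$. By ergodicity of $B$, $U^+_K(0)\to\mathfrak m$ in mean square, so that $\mathfrak m\ge\frac45b$.

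It remains to prove the ordering. Let $\chi$ be a stationary square integrable field, measurable at time $s$, and let $f$ be a bounded function on $[s,1]$ with integral zero. Adding $f(t)\chi$ to $u^+_t$ does not change $U^+$. By minimality, $\E[\chi\int\rmd t\,f(t)u^+_t]=0$, so $u^+_t(x)$ is a martingale. By Blumenthal's zero-one law, $u_t^\pm(x)\to\pm\mathfrak m$ in mean square as $t\to0$. By \eqref{sub}, $u^+\vee u^-$ is also a minimizer, so its mean is also constant in time. Thus $\E(u_t^--u_t^+)_+$ does not depend on $t$, and it vanishes as $t\to0$.
\end{proof}

We now transfer $u^\pm$ to the torus. Divide $\bb T_\ell$ into $2^d$ cubes $C_i$ of side $\ell/2$, whose boundaries we call \emph{seams}. Identify $\bb T_\ell$ with the cube of side $\ell$ concentric with $C_i$, and extend the noise independently to a noise $B^i$ on $\bb R^d$. Set $u_\ell^\pm=u^\pm(B^i)$ on $C_i$.

The variable $u^\pm(x)$ can be approximated in mean square by functions of the noise in a bounded neighborhood of $x$. Hence $|u^\pm(B^i)-u^\pm(B^j)|_x\to0$ uniformly over the points within distance $\ell/8$ of both $C_i$ and $C_j$. By \eqref{loc1} and \eqref{loc2},
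\begin{equation}
\label{ref}
\int_{\bb T_\ell}|e_x(u_\ell^\pm)-e_0|=o(\ell^{d-1}).
\end{equation}

\begin{proposition}
\label{p:Z}
As $\ell\to\infty$, $\inf\mc E_\ell=e_0\ell^d+o(\ell^{d-1})$. In particular, $D(u_\ell^\pm)=o(\ell^{d-1})$.
\end{proposition}

\begin{proof}
The upper bound is given by \eqref{ref}. For the lower bound we unroll an almost optimal control on the torus into a stationary one. It suffices to argue along a subsequence of any given sequence of sides $\ell$.

Let $X=b\phi$, with $\phi$ distributed as $\mu_{\beta,\ell}$, and let $y_t=tX+B_t'$, with $B'$ an independent cylindrical Brownian motion. The F\"ollmer control of $\rho$ is $u_t^*=\E[X|y_t]$, with its innovation $B^*$ as noise. Let $\Sigma_\ell$ be the spectral measure of $X$. By \eqref{coer} its restriction to $|q|\le1$ has bounded mass, so we may assume that this restriction converges. We can then choose $K=K_\ell\to\infty$ so slowly that $K/\ell\to0$ and
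\begin{equation}
\label{spec}
\lim_{\delta\to0}\varlimsup_{\ell\to\infty}\Sigma_\ell(K^{-2}<|q|\le\delta)=0 .
\end{equation}

\smallskip
\noindent\emph{Step 1.} Let $y_Q$ be the average of $y=y_1$ over a cube $Q$ of side $K$. Then
\begin{equation}
\label{germ}
\lim_{s\to0}\varlimsup_{\ell\to\infty}\ \sup_{t\in[s/2,s]}\ \sup_{x\in Q}\ \E|u_t^*(x)-y_Q|^2=0 .
\end{equation}

For $t\le\frac14$ let $z=y_{t+1/2}-y_t$, so that $\E[z|y_t]=u_t^*/2$. The pair $(y_t,z)$ has the law of $(y_{t+1/2}-y_{1/2},y_{1/2})$, and $\E\|u^*_s\|^2$ increases in $s$. The mutual information of $y_t$ and $z$ is therefore at most
\[
\frac12\int_{1/2}^{1/2+t}\!\rmd s\,\E\|u_s^*\|^2\le Ct\ell^d .
\]
By Gaussian domination, $\log\E\,\rme^{(z,f)}\le C\delta^{-2}\|f\|^2$ for $f=\Pi_\delta^\perp f$ and $\delta\le1$. Apply the entropy inequality given $y_t$, with $f=c\delta^2\Pi_\delta^\perp u_t^*$. This yields
\[
\E|\Pi_\delta^\perp u_t^*(x)|^2\le Ct\delta^{-2}.
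\]

The modes $K^{-2}<|q|\le\delta$ of both $u_t^*$ and $X$ are controlled by \eqref{spec}. Comparing $u_t^*$ with the estimator $y_t/t$, the modes $|q|\le K^{-2}$ of $u_t^*-X$ contribute $o(1)/t$. The same modes of $X$ vary on $Q$ by $O(1/K)$ in mean square norm. Finally, the noise and the modes $|q|>\delta$ of $X$ contribute at most $C\delta^{-2}K^{-d}$ to $\E y_Q^2$. The choice $\delta=s^{1/4}$ proves \eqref{germ}.

\smallskip
\noindent\emph{Step 2.} We reveal the averages near the seams at time zero. Take a family $\mc Q$ of disjoint cubes of side $K$, centered on the faces of the $C_i$, that cover these faces except for a neighborhood of width $O(K)$ of their edges. Let $\omega=(\omega_Q)_{Q\in\mc Q}$, with $\omega_Q=\lfloor Ky_Q\rfloor/K$. Its Shannon entropy satisfies
\[
H_\omega\le C(\ell/K)^{d-1}\log K=o(\ell^{d-1}).
\]
Let $(B,u^\omega)$ be the control that first samples $\omega$ and then follows the F\"ollmer control of $\rho(\cdot|\omega)$. It generates the same process $(y_t)$, and $B$ is independent of $\omega$. Moreover, $u^*$ is the projection of $u^\omega$ on the filtration of $(y_t)$. Hence
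\[
D(u^\omega)=H_\omega,\qquad\int|u^\omega-u^*|_x^2=2H_\omega .
\]
Denote by $u$ the process $u^*$ regarded as a control with noise $B$. It is bounded, and $D(u)\le4H_\omega$ by \eqref{semi}. Since $B_1^*-B_1=U^\omega-U^*$, Proposition~\ref{p:P} (ii) gives
\[
|e_x(u)-\ell^{-d}\inf\mc E_\ell|\le C\int\!\rmd z\,S(x-z)|u^\omega-u^*|_z .
\]
The average of $e_x(u)$ over the cubes of $\mc Q$ therefore tends to $e_0$.

\smallskip
\noindent\emph{Step 3.} Extend the cubes $C_i$ periodically to $\bb R^d$. Take a noise on $\bb R^d$ and an independent sample of $\omega$. For each $i$, the noise in the cube of side $\ell$ concentric with $C_i$ is a noise on $\bb T_\ell$. Sample $u^i$ from the conditional law of $u$ given this noise and $\omega$, independently for different $i$. We claim that, if $Q\in\mc Q$ lies between $C_i$ and $C_j$, the average of $|u^i-u^j|_x$ over $x\in Q$ and $Q\in\mc Q$ tends to zero.

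Choose $Q$ uniformly in $\mc Q$ and tile the pair $(u^i,u^j)$ restricted to $Q$. By Step 2 we obtain jointly stationary minimizing sequences $u',u''$. By \eqref{sub}, $u'\vee u''$ is minimizing too. For any stationary $\hat u$, replacing $\hat u_t$ by $\hat u_t-\E\hat u_t+\E\hat U$ leaves $\hat U$ unchanged, so that
\[
\int_0^1\!\rmd t\,(\E\hat u_t-\E\hat U)^2\le2(e(\hat u)-e_0).
\]
Hence the function $t\mapsto\E|u_t'-u_t''|=\E(2(u_t'\vee u_t'')-u_t'-u_t'')$ is within $o(1)$ of a constant in $L^2(\rmd t)$. On $[s/2,s]$, with $s$ small, both $u_t^i$ and $u_t^j$ are close to the same $\omega_Q$, by \eqref{germ}. The constant must therefore tend to zero, and \eqref{mid} proves the claim.

\smallskip
\noindent\emph{Conclusion.} For $a\in[-K/4,K/4]^d$, let $\tilde u=u^i$ on $C_i+a$. Its law is periodic with period $\ell$. After a random shift it is stationary, so its energy per period is at least $e_0\ell^d$. By \eqref{loc1}, \eqref{loc2}, and Step 3, the average of this energy over $a$ is at most
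\[
\mc E_\ell(u)+C\ell^{d-1}\big(o(1)+\rme^{-cK}+K/\ell\big)=\inf\mc E_\ell+o(\ell^{d-1}). \qedhere
\]
\end{proof}

\section{Large deviation principle at fixed temperature}
\label{sec:7}

Let $Q_L$ be a cube of side $L$, and let $\bb H$ be a half-space whose boundary passes through its center and is parallel to a face. Let $u^{\bb H}$ be equal to $u^+$ on $\bb H$ and to $u^-$ elsewhere. Call a control on $\bb R^d$ \emph{admissible} if it is bounded by $2|u^+|_x$ and equals $u^{\bb H}$ outside the concentric \emph{inner cube} of side $L-\sqrt L$. Define
\begin{equation}
\label{tau}
\tau_\beta=\varliminf_{L\to\infty}\frac1{L^{d-1}}\inf_{u\text{ admissible}}\int_{Q_L}\!\rmd x\,(e_x(u)-e_0).
\end{equation}
By Lemma~\ref{l:cov} and Proposition~\ref{p:phase}, the infimum does not depend on the position or orientation of $Q_L$. The choice $u=u^{\bb H}$ and \eqref{loc1} give $\tau_\beta<\infty$.

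For $E\subset\bb T$ we set $f_E=2\,\id_E-1$, and we let $u_\ell^E$ be equal to $u_\ell^+$ on $\ell E$ and to $u_\ell^-$ elsewhere.

\subsection*{Lower bound}

By density \cite{AFP} and translation invariance, it suffices to consider neighborhoods of $f_E$, where $E$ is a polyhedral set with no face lying on the seams. Let $\tau'>\tau_\beta$. Choose $L$ large and an admissible control for which the integral in \eqref{tau} is at most $\tau'L^{d-1}$.

Place adjacent copies of $Q_L$ along the faces of $\ell E$, with $\bb H$ on the side of $\ell E$, keeping at distance $\sqrt\ell$ from the edges and from the seams. The area left uncovered is $o(\ell^{d-1})$. In each copy contained in $C_i$, use a copy of the chosen control with noise $B^i$. Elsewhere use $u_\ell^E$. Call $u$ the resulting control.

Each inner cube is at distance $\sqrt L/2$ from the complement of its copy of $Q_L$. By \eqref{loc1} and \eqref{loc2}, each copy therefore contributes at most $\tau'L^{d-1}+CL^d\rme^{-c\sqrt L}+o(1)$ to $\int(e_x(u)-e_0)$. Outside the copies, $|e_x(u)-e_x(u_\ell^\pm)|$ decays exponentially in the distance from $\ell\partial E$ and from the inner cubes, where the sign is that of $f_E(x/\ell)$. By \eqref{ref} and Proposition~\ref{p:Z},
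\begin{equation}
\label{rec}
\varlimsup_{\ell\to\infty}\ell^{1-d}D(u)\le\big(\tau'+CL\rme^{-c\sqrt L}\big)\Per(E).
\end{equation}
Since $U^\pm_K\to\pm\mathfrak m$ in mean square, \eqref{yU} and \eqref{phiy} show that $\sigma\to f_E$ in $\mathbf Q$-probability. The lower bound in Theorem~\ref{t:1} follows from \eqref{lb}.

\subsection*{Tightness}

\begin{lemma}
\label{l:tight}
Let $(\mathbf Q,u)$ be as at the end of Section~\ref{sec:4}, with $H\le a\ell^{d-1}$. Then the laws of $\sigma$ under $\mathbf Q$ are tight in $L^1(\bb T)$, and every limit in law $f$ satisfies $\E J(f)\le Ca$.
\end{lemma}

\begin{proof}
By \eqref{chain}, \eqref{yU}, and \eqref{phiy}, $\sigma$ and $\sign\bar y_K(\ell\,\cdot)$ are close in $L^1$, in probability. For $N\in4\bb N$, divide $\bb T_\ell$ into $N^d$ equal cubes. Let $\sigma^N$ be the rescaled function equal on each cube to the sign of the average of $\bar y$. The concentric $(\ell/N)$-windows form $4^d$ families of disjoint windows. By Proposition~\ref{p:peierls}, on average at most $CaN^{d-1}+o(1)$ of them are not good. Using also \eqref{chain} with $K'=\ell/N$,
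\[
\varlimsup_{\ell\to\infty}\E J(\sigma^N)\le Ca,\qquad\varlimsup_{\ell\to\infty}\E\|\sigma-\sigma^N\|_1\le Ca/N .
\]
Since $\sigma^N$ takes finitely many values and $J$ is lower semicontinuous, both claims follow.
\end{proof}

Applied to the controls in \eqref{rec}, the lemma gives $\Per(E)\le C\tau_\beta\Per(E)$. Hence $\tau_\beta>0$.

\subsection*{Upper bound}

\begin{proposition}
\label{p:inf}
Let $E$ have finite perimeter. If $u$ is a sequence of controls on $\bb T_\ell$ for which $\sign\bar y_{K_\ell}(\ell\,\cdot)\to f_E$ in $L^1$, in probability, then $\varliminf_\ell\ell^{1-d}D(u)\ge\tau_\beta\Per(E)$.
\end{proposition}

\begin{proof}
We may assume that $D(u)=O(\ell^{d-1})$. After a translation, we may also assume that the perimeter measure of $E$ does not charge the rescaled seams. If $u',u''$ are bounded and $\hat u=u'\id_A+u''\id_{A^{\rm c}}$, then \eqref{loc1} gives
\begin{multline}
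\label{cut}
\int_A|e_x(\hat u)-e_x(u')|+\int_{A^{\rm c}}|e_x(\hat u)-e_x(u'')|\\
\le C\int_A\!\rmd x\int_{A^{\rm c}}\!\rmd z\,S(x-z)\big(|u'-u''|_x+|u'-u''|_z\big).
\end{multline}
Moreover, by the translation estimate for $BV$ functions, for every closed $Z\subset\bb T$,
\begin{equation}
\label{bv}
\varlimsup_{\ell\to\infty}\ell^{1-d}\int_{\ell Z}\!\rmd x\int\!\rmd z\,S(x-z)|\id_{\ell E}(x)-\id_{\ell E}(z)|\le C\Per(E;Z).
\end{equation}

\smallskip
\noindent\emph{Step 1: truncation.} Let $\bar u=(u\wedge u_\ell^+)\vee u_\ell^-$. Then $u_\ell^-\le\bar u\le u_\ell^+$, so $\bar u$ is bounded by $2|u^+|_x$. By \eqref{sub} and Proposition~\ref{p:Z},
\[
D(\bar u)\le D(u)+o(\ell^{d-1}),
\]
and all the maxima and minima involved have excess energy $O(\ell^{d-1})$.

Fix $K$ and choose $x$ uniformly. By \eqref{chain}, except with probability $C/K+o(1)$, the $K$-averages at $x$ of all these controls are within $b/5$ of $\pm b$, and those of $u_\ell^\pm$ have sign $\pm$. Since $u\wedge u_\ell^++u\vee u_\ell^+=u+u_\ell^+$, the first truncation then preserves the sign of the $K$-average. So does the second. Using \eqref{chain} with $K'=K_\ell$ and \eqref{yU}, we conclude that
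\begin{equation}
\label{sg}
\lim_{K\to\infty}\varlimsup_{\ell\to\infty}\ell^{-d}\int\!\rmd x\,\bb P\big(\sign\bar U_K(x)\ne f_E(x/\ell)\big)=0 .
\end{equation}

\smallskip
\noindent\emph{Step 2: convergence to the pure phases.} We claim that
\begin{equation}
\label{strong}
\int|\bar u-u_\ell^E|_x=o(\ell^d).
\end{equation}
Let $u'$ be equal to $\bar u$ on $\ell E$ and to $u_\ell^+$ elsewhere. Let $u''$ be equal to $u_\ell^-$ on $\ell E$ and to $\bar u$ elsewhere. By \eqref{cut}, \eqref{bv}, and \eqref{ref}, $D(u')+D(u'')=O(\ell^{d-1})$. By \eqref{sg}, tiling $u'$ produces a positive sequence. Hence $\ell^{-d}\int\E U'\ge\mathfrak m-o(1)$.

On the other hand $u'\le u_\ell^+$ and $\E U_\ell^+=\mathfrak m$. So $u_\ell^+-u'$ tends to zero in mean per unit volume. It is dominated by $u_\ell^+-u_\ell^-$, which is square integrable with a law independent of $x$ and $\ell$, so the convergence holds in mean square. The same argument applies to $u''$, and \eqref{strong} follows.

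\smallskip
\noindent\emph{Step 3: energy near the interface.} Let $\delta>0$, and allow constants to depend on $E$. By De Giorgi's structure theorem and the Vitali covering theorem \cite{AFP}, there are finitely many disjoint closed cubes $Q_j\subset\bb T$ with the following properties. They avoid the rescaled seams, and each is centered on the reduced boundary of $E$, with a face parallel to the boundary of the tangent half-space $\bb H_j$. If $r_j$ is the side of $Q_j$, and $Z$ is the complement of the open concentric cubes of sides $(1-\delta)r_j$, then
\[
|(E\triangle\bb H_j)\cap Q_j|\le\delta^2r_j^d,\qquad\Big|\sum_jr_j^{d-1}-\Per(E)\Big|\le\delta,\qquad\Per(E;Z)\le C\delta .
\]
Let $d_j(x)=|\bar u-u_\ell^E|_x+\id_{\ell((E\triangle\bb H_j)\cap Q_j)}(x)$. Average over the concentric cubes with side between $(1-\delta)r_j$ and $(1-\delta/2)r_j$, and use \eqref{strong}. We find one of them, $Q_j'$, depending on $\ell$, such that
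\begin{equation}
\label{slice}
\int\!\rmd x\,\rme^{-c\dist(x,\ell\partial Q_j')}d_j(x)\le\big(C\delta r_j^{d-1}+o(1)\big)\ell^{d-1}.
\end{equation}
Let $C_i$ contain $\ell Q_j$. With the noise $B^i$, consider the control on $\bb R^d$ equal to $\bar u$ on $\ell Q_j'$ and to $u^{\ell\bb H_j}$ elsewhere. It is admissible for the cube $Q_L$ whose inner cube is $\ell Q_j'$. The integral of $|e_x(u^{\ell\bb H_j})-e_0|$ over $Q_L\setminus\ell Q_j'$ is $O(L^{d-3/2})$. By \eqref{tau}, \eqref{loc2}, \eqref{cut}, and \eqref{slice},
\begin{equation}
\label{near}
\sum_j\int_{\ell Q_j'}(e_x(\bar u)-e_0)\ge\big(\tau_\beta\Per(E)-C\delta-o(1)\big)\ell^{d-1}.
\end{equation}

\smallskip
\noindent\emph{Step 4: energy away from the interface.} Let $A=\ell(E\setminus\bigcup_jQ_j')$ and apply \eqref{cut} to $\hat u=\bar u\id_A+u_\ell^+\id_{A^{\rm c}}$. On the right-hand side, the pairs with $z\notin\ell E$ are controlled by \eqref{bv}, since $A\subset\ell Z$. For the remaining pairs, $x$ and $z$ lie in $\ell E$ on opposite sides of some $\ell\partial Q_j'$, and these are controlled by \eqref{slice}. By Proposition~\ref{p:Z}, $\int(e_x(\hat u)-e_0)\ge-o(\ell^{d-1})$. Together with \eqref{ref}, this gives
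\[
\int_A(e_x(\bar u)-e_0)\ge-(C\delta+o(1))\ell^{d-1}.
\]
The same bound holds with $E^{\rm c}$ in place of $E$. Adding the two bounds to \eqref{near} and using Proposition~\ref{p:Z} again,
\[
D(\bar u)\ge\big(\tau_\beta\Per(E)-C\delta-o(1)\big)\ell^{d-1}.
\]
By Step 1, the proof is completed by letting $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:1}: upper bound]
Pass to a subsequence along which $-\ell^{1-d}\log\mu_{\beta,\ell}(\sigma\in\mc C)$ has a finite limit $a$. By Lemma~\ref{l:tight}, along a further subsequence the conditional law of $\sigma$ converges to a law carried by $\mc C\cap\{J<\infty\}$. Choose $f_E\in\mc C$ in its support, with $E$ of finite perimeter. If $\delta_\ell\to0$ slowly enough, then
\[
-\log\mu_{\beta,\ell}(\|\sigma-f_E\|_1<\delta_\ell)\le(a+o(1))\ell^{d-1}.
\]
Condition on this event. As in the proof of Lemma~\ref{l:tight}, the associated controls satisfy the hypothesis of Proposition~\ref{p:inf}. Hence $a\ge\tau_\beta\Per(E)\ge\tau_\beta\inf_{\mc C}J$.
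\end{proof}

\begin{proof}[Proof of \eqref{vdw}]
Fix $f$ with $0<J(f)<\infty$. Let $J_\delta^{\rm o}$ and $J_\delta^{\rm c}$ be the infima of $J$ over the open and closed balls of radius $\delta$ around $f$. Take $K=\sqrt\ell$. For each $\beta$, choose $\ell_\beta\ge\beta$ so large that the bounds of Theorem~\ref{t:1} for these two balls hold at $\ell=\ell_\beta$ up to an additive error of one.

The map $h\mapsto\sign h$ is continuous in $L^1$ at every point where $J$ is finite. Hence the large deviation principle of Section~\ref{sec:5} holds also for $\sigma$, along $(\beta,\ell_\beta)$. Comparing the two sets of bounds,
\[
J_\delta^{\rm c}\,\varlimsup_{\beta\to\infty}\frac{\tau_\beta}\beta\le C_WJ_\delta^{\rm o},\qquad J_\delta^{\rm o}\,\varliminf_{\beta\to\infty}\frac{\tau_\beta}\beta\ge C_WJ_\delta^{\rm c}.
\]
By lower semicontinuity, both infima tend to $J(f)$ as $\delta\to0$.
\end{proof}

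\end{document}
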